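\documentclass[11pt,twoside]{amsart}

\usepackage{amsfonts,amsmath,amssymb,enumerate}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}{Remark}[theorem]

\newenvironment{example}{\noindent \textbf{Example}.}{\hfill $\square$}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\rk}{rk}

\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\HH{\mathcal{H}}
\def\KK{\mathcal{K}}

\begin{document}

\title[Rationality of moduli of hypersurfaces]{Differential operators, double bundles and rationality of moduli of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

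\begin{abstract}
Let $\HH_{d,n}$ be the moduli space of complex hypersurfaces of degree $d$ in $\P^{n-1}$. For $d$ large with respect to $n$, we construct an invariant linear system of differential operators with exactly one member annihilating a general form of degree $d$. It follows that $\HH_{d,n}$ is rational as soon as it is stably rational, and that it is rational for every large $d$ when $n$ divides $420$. This covers all hypersurfaces of dimension at most five, and in particular surfaces in $\P^3$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{intro}

The double bundle method was introduced by Bogomolov and Katsylo \cite{BK} to prove the rationality of quotients of irreducible representations. Katsylo \cite{K89} used it to show that the moduli space of plane curves of degree $d$ is rational when $d$ is a large multiple of $3$. Other congruence classes were treated by Shepherd-Barron \cite{SB}, and B\"ohning and von Bothmer \cite{BvB} completed the proof for all large $d$. With the help of a computer, B\"ohning, von Bothmer and Kr\"oker \cite{BBK} then obtained rationality for all but fifteen values of $d$.

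The same question can be asked about the moduli space $\HH_{d,n}$ of hypersurfaces of degree $d$ in $\P^{n-1}$. It is a basic instance of the rationality problem for invariants of connected groups, see \cite{D} and \cite[Section 2.4]{B}. For $n\geq 4$ and $d\geq 3$, the only case of rationality that we have found in the literature is the classical one of cubic surfaces.

The stable birational type of $\HH_{d,n}$ is better understood. Let $K_n$ be the field of rational invariants of two $n\times n$ matrices under conjugation, and let $A_n$ be the generic division algebra over $K_n$. Write $Z_{n,e}$ for the function field of the Severi--Brauer variety of $A_n^{\otimes e}$. For $d\geq 4$, the function field of $\HH_{d,n}$ is stably isomorphic to $Z_{n,e}$, where $e=\gcd(d,n)$. Thus, when $d$ and $n$ have a common factor, the problem involves the invariants of matrices, whose stable rationality is known for the divisors $n$ of $420$ \cite{P,F3,F4,BLB,K90,Sch,Sal}.

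We show that in large degree no stabilization is needed, whatever the value of $\gcd(d,n)$.\\

\noindent\textbf{Theorem \ref{main}.} \emph{For every $n\geq 3$ there is an integer $d_0(n)$ with the following property. Let $d\geq d_0(n)$ and $e=\gcd(d,n)$. Then $\C(\HH_{d,n})$ is isomorphic to a purely transcendental extension of $Z_{n,e}$, and $\HH_{d,n}$ is rational if and only if it is stably rational. It is rational provided that, for each prime $p$ dividing $e$, the largest power of $p$ dividing $n$ is at most $7$.}\\

\noindent\textbf{Corollary \ref{cor420}.} \emph{If $n\geq 3$ divides $420$, then $\HH_{d,n}$ is rational for all sufficiently large $d$. In particular this holds for hypersurfaces in $\P^3$, $\P^4$, $\P^5$ and $\P^6$.}\\

To prove this we attach to a general form a linear differential equation that it satisfies. The solutions of such an equation form a vector space, so this presents the space of forms as a projective bundle. Let $R_d$ be the space of forms of degree $d$ in $n$ variables.\\

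\noindent\textbf{Theorem \ref{unique}.} \emph{Fix $n\geq 3$. For every large $d$ there are a positive multiple $c$ of $n$ and an $SL_n$-submodule $U\subset \Hom(R_d,R_{d-c})$, containing the operators of order $c$ with constant coefficients, with the following property. Let $\Omega\subset\P(U)$ be the open set of surjective operators and $\KK$ the bundle of their kernels. Then the natural map $\P(\KK)\to\P(R_d)$ is birational. Moreover, $c$ and $\rk\KK$ tend to infinity with $d$.}\\

The form of this statement, and the idea of assembling $U$ from summands of a tensor product of a symmetric power and a dual symmetric power, come from the work on plane curves in \cite{K89,BBK}. The difficulty in the double bundle method is a condition of maximal rank, which is checked in \cite{K89} by an induction for ternary forms and in \cite{BBK} by machine. Our observation is that the condition follows from a dimension count, in any number of variables, once $c$ is a large enough multiple of $d^{1-1/n}$. The price is that only about $d^{1/n}$ summands are available, all of them large, and their dimensions must add up to one prescribed number. We solve this additive problem with iterated differences, a device familiar from the study of sums of distinct values of a fixed polynomial \cite{G}.\\

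\textbf{Notation.} We work over $\C$ and keep the following conventions.
\begin{itemize}
\item $R=\C[x_1,\dots,x_n]$ and $R^{\vee}=\C[y_1,\dots,y_n]$. The group $SL_n$ acts on $R_1$ by the standard representation and on $R_1^{\vee}$ by its dual. We identify $R_k^{\vee}$ with the dual of $R_k$ by letting $y_i$ act as $\partial/\partial x_i$.
\item $m=n-1$ and $h_k=\dim R_k=\binom{k+m}{m}$, with $h_{-1}=0$.
\item $G=PGL_n$, and $M_n$ is the algebra of $n\times n$ matrices.
\item $\P(E)$ is the space of lines in a vector space or vector bundle $E$.
\item $X/G$ is any variety with function field $\C(X)^G$, and $\sim$ denotes birational equivalence. Thus $\HH_{d,n}\sim\P(R_d)/G$.
\item Fields are finitely generated over $\C$. We write $FF'$ for the field of fractions of $F\otimes_{\C}F'$. We write $F\approx F'$ if $F$ and $F'$ have purely transcendental extensions that are isomorphic over $\C$.
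\item In asymptotic statements $n$ is fixed and $d\to\infty$. Implied constants depend only on $n$, and $u\asymp v$ means that $u=O(v)$ and $v=O(u)$.
\end{itemize}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Preliminaries}\label{prelim}

This section collects the facts about stable birational types that we need. They are standard, and we include short proofs of those that we use in a particular form. For central simple algebras and Severi--Brauer varieties we refer to \cite{GS}.

\begin{definition}
An action of $G$ on an irreducible variety is generically free if a general point has trivial stabilizer. An $SL_n$-module has weight $k$ if each scalar matrix $\zeta\in SL_n$ acts on it by $\zeta^k$. We use the same term for $SL_n$-equivariant vector bundles on a $G$-variety. Those of weight $0$ are the $G$-vector bundles.
\end{definition}

The module $R_k$ has weight $k$. For $n\geq 3$ and $k\geq 4$, a general hypersurface of degree $k$ in $\P^{n-1}$ has no nontrivial projective automorphism \cite{MM,Po}. Hence $G$ acts generically freely on $\P(R_k)$ and on $\P(R_k^{\vee})$.

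\begin{lemma}[No-name lemma, {\cite{BK}, \cite[Section 4.3]{CGR}}]\label{noname}
Let $G$ act generically freely on $X$, and let $\mathcal{E}$ be a $G$-vector bundle of rank $r$ on $X$. Over a dense invariant open subset of $X$, the bundle $\mathcal{E}$ has a frame of invariant sections. In particular $\mathcal{E}/G\sim X/G\times\P^r$ and $\P(\mathcal{E})/G\sim X/G\times\P^{r-1}$.
\end{lemma}

\subsection{Generic algebras}
In this subsection $n=2$ is allowed. The action of $G$ on $M_n\oplus M_n$ by conjugation is generically free. The generic fiber of the quotient map is therefore a $G$-torsor over $K_n=\C(M_n\oplus M_n)^G$. It is the torsor $\Isom(A_n,M_n)$ for a central simple $K_n$-algebra $A_n$ of degree $n$. The class $\alpha_n\in\Br(K_n)$ of this algebra satisfies $n\alpha_n=0$.

\begin{theorem}[Procesi \cite{P}, Formanek \cite{F3,F4}, Bessenrodt--Le Bruyn \cite{BLB}]\label{matrices}
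The field $K_n$ is rational over $\C$ for $n=2,3,4$, and stably rational for $n=5,7$.
\end{theorem}

For $\beta_1,\dots,\beta_s\in\Br(F)$, let $F\langle\beta_1,\dots,\beta_s\rangle$ be the function field of a product of Severi--Brauer varieties with these classes. Up to $\approx$, it depends only on the subgroup generated by the $\beta_i$. Indeed, given two such products for the same subgroup, each becomes a product of projective spaces over the function field of the other. With this notation $Z_{n,e}\approx K_n\langle e\alpha_n\rangle$.

\begin{lemma}\label{stabletype}
Let $E$ be an $SL_n$-module of weight $k$ such that $G$ acts generically freely on $\P(E)$. Then $\C(\P(E))^G\approx Z_{n,e}$, where $e=\gcd(k,n)$.
\end{lemma}
\begin{proof}
By Lemma \ref{noname}, the quotient of $\P(E)\times(M_n\oplus M_n)$ by $G$ is stably birational to $\P(E)/G$. Its generic fiber over $(M_n\oplus M_n)/G$ is the twist of $\P(E)$ by the torsor above. Since $E$ has weight $k$, this twist is a Severi--Brauer variety of class $\pm k\alpha_n$. Finally, $k\alpha_n$ and $e\alpha_n$ generate the same group.
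\end{proof}

\begin{lemma}\label{versal}
If $B$ is a central simple algebra of degree $n$ over a field $F$, then
$$
(FK_n)\langle \alpha_n-[B]\rangle\approx F.
$$
\end{lemma}
\begin{proof}
The inclusion $G\subset\P(M_n)$ is equivariant for left and right translations. Twisting it shows that the $FK_n$-variety $\Isom(A_n,B)$ is open in a Severi--Brauer variety of class $\pm(\alpha_n-[B])$. On the other hand, $\Isom(A_n,B)$ is the generic fiber of the rational map of $F$-varieties
$$
\big(\Isom(M_n,B)\times(M_n\oplus M_n)\big)/G\dashrightarrow (M_n\oplus M_n)/G .
$$
The source is $B\oplus B$, which is an affine space over $F$.
\end{proof}

For $e=n$, the reduction to prime powers in the next proof is due to Katsylo, Schofield and Saltman \cite{K90,Sch,Sal}.

\begin{proposition}\label{stablyrational}
Let $e$ divide $n$. Assume that, for each prime $p$ dividing $e$, the largest power of $p$ dividing $n$ is at most $7$. Then $Z_{n,e}\approx\C$.
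\end{proposition}
\begin{proof}
Suppose first that $n=n_1n_2$ with $n_1,n_2>1$ coprime, and write $e=e_1e_2$ with $e_i$ dividing $n_i$. We claim that
\begin{equation}\label{product}
Z_{n,e}\approx Z_{n_1,e_1}Z_{n_2,e_2}.
\end{equation}
By primary decomposition, $A_n\cong B_1\otimes B_2$ with $B_i$ central simple of degree $n_i$ over $K_n$. Two elements of coprime orders in an abelian group generate the same subgroup as their sum. Hence the two triples
$$
\big(\alpha_n-\alpha_{n_1}-\alpha_{n_2},\ e_1\alpha_{n_1},\ e_2\alpha_{n_2}\big)
\qquad\text{and}\qquad
\big(\alpha_{n_1}-[B_1],\ \alpha_{n_2}-[B_2],\ e\alpha_n\big)
$$
generate the same subgroup of $\Br(K_nK_{n_1}K_{n_2})$, namely the one generated by $\alpha_n-\alpha_{n_1}-\alpha_{n_2}$ and $e\alpha_n$. The field obtained by splitting the first triple is stably isomorphic to $F=Z_{n_1,e_1}Z_{n_2,e_2}$, by Lemma \ref{versal} with $B=A_{n_1}\otimes A_{n_2}$. The field obtained by splitting the second is stably isomorphic to $Z_{n,e}$, by two applications of the same lemma. This proves \eqref{product}.

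We may now assume that $n$ is a prime power. If $e=1$, apply Lemma \ref{versal} with $F=\C$. If $e=n$, then $n\leq 7$ and $Z_{n,n}\approx K_n$, so Theorem \ref{matrices} applies.

The only other case is $(n,e)=(4,2)$. The action on $\wedge^2\C^4$ identifies $PGL_4$ with $PSO_6$. Lemma \ref{stabletype}, applied to $E=\Hom(\C^6,\wedge^2\C^4)$, gives $Z_{4,2}\approx\C(PGL_6)^{PSO_6}$. The map $g\mapsto(g^tg,\det g)$ identifies this quotient with the variety of pairs $(q,\tau)$, where $q$ is an invertible symmetric $6\times 6$ matrix and $\tau^2=\det q$, modulo $(q,\tau)\mapsto(\lambda q,\lambda^3\tau)$. Setting $q_{66}=1$ and solving the equation for $q_{11}$ shows that it is rational.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Differential Operators}\label{operators}

From now on $n\geq 3$. In this section we fix positive integers $a,c,J$ with $J\leq a$, and put $d=a+c$. An element $s(x,y)=\sum_{|\gamma|=J}x^{\gamma}q_{\gamma}(y)$ of $R_J\otimes R^{\vee}_{c+J}$ defines an operator
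$$
D_s\colon R_d\to R_a,\qquad D_s(f)=\sum_{|\gamma|=J}x^{\gamma}\,q_{\gamma}(\partial_x)f .
$$
The assignment $s\mapsto D_s$ is $SL_n$-equivariant. The transpose of $D_s$ is
$$
D_s^t\colon R_a^{\vee}\to R_d^{\vee},\qquad D_s^t(u)=\sum_{|\gamma|=J}q_{\gamma}(y)\,\partial_y^{\gamma}u .
$$
On a power of a linear form it is given by
\begin{equation}\label{symbol}
D_s^t\big((\xi\cdot y)^a\big)=\frac{a!}{(a-J)!}\,(\xi\cdot y)^{a-J}\,s(\xi,y),\qquad \xi\in\C^n .
\end{equation}
Thus $s\mapsto D_s$ is injective. We denote its image by $\mathcal{D}\subset\Hom(R_d,R_a)$.

Multiplication by the invariant $\epsilon=\sum x_iy_i$ embeds $R_{j-1}\otimes R^{\vee}_{c+j-1}$ in $R_j\otimes R^{\vee}_{c+j}$. Choosing invariant complements, we obtain a decomposition into $SL_n$-submodules
$$
\mathcal{D}=W_0\oplus W_1\oplus\cdots\oplus W_J,\qquad \dim W_j=h_jh_{c+j}-h_{j-1}h_{c+j-1},
$$
in which $W_0$ is the image of $\epsilon^JR_c^{\vee}$. Using $h_{k-1}=h_k\cdot k/(k+m)$, one finds $\dim W_j=P(j)$, where
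\begin{equation}\label{P}
P(x)=\frac{2x+c+m}{m!\,(m-1)!}\ \prod_{i=1}^{m-1}(x+i)(x+c+i).
\end{equation}

\begin{lemma}\label{surjective}
The summand $W_0$ consists of the operators $q(\partial_x)$ with $q\in R_c^{\vee}$. Each of its nonzero elements is surjective.
\end{lemma}
\begin{proof}
Powers of linear forms span $R_a^{\vee}$. So for $s=\epsilon^Jq$, formula \eqref{symbol} shows that $D_s^t$ is multiplication by $\frac{a!}{(a-J)!}\,q$. This is injective when $q\neq 0$.
\end{proof}

The other operators in $\mathcal{D}$ need not be surjective, but they are close to it when $J$ is small.

\begin{lemma}\label{rank}
Every nonzero $D\in\mathcal{D}$ has rank at least $h_{a-J}$.
\end{lemma}
\begin{proof}
Setting $y_n=1$ identifies $R_l^{\vee}$ with the polynomials of degree at most $l$ in variables $z_1,\dots,z_m$. On $R_l^{\vee}$, the derivative $\partial/\partial y_i$ becomes $\partial/\partial z_i$ for $i<n$, and $\partial/\partial y_n$ becomes $l-\sum z_i\,\partial/\partial z_i$. Hence $D^t$ is the restriction to polynomials of degree at most $a$ of a nonzero differential operator $\delta$ on $\C^m$, with polynomial coefficients and of some order $k\leq J$.

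The principal symbol of $\delta$ is nonzero at some nonzero cotangent vector. After an affine change of coordinates, which preserves degrees, we may take this vector to be $dz_1$ at the origin. Then
$$
\delta=p\,\frac{\partial^k}{\partial z_1^k}+\delta',
$$
where $p(0)\neq 0$ and every term of $\delta'$ involves fewer than $k$ derivatives with respect to $z_1$. If $u=z_1^lv$ with $l\geq k$ and $v$ not divisible by $z_1$, then
$$
\delta(u)\equiv \frac{l!}{(l-k)!}\,p\,v\,z_1^{l-k}\not\equiv 0\pmod{z_1^{l-k+1}}.
$$
So $\delta$ is injective on the multiples of $z_1^k$. Those of degree at most $a$ form a space of dimension $h_{a-k}\geq h_{a-J}$.
\end{proof}

\begin{proposition}\label{doublebundle}
Let $U$ be a linear subspace with $W_0\subset U\subset\mathcal{D}$ and $\dim U=h_a+1$, and assume that
\begin{equation}\label{key}
h_c>h_a-h_{a-J}.
\end{equation}
Let $\Omega\subset\P(U)$ be the open set of surjective operators, and let $\KK\subset R_d\otimes\mathcal{O}_{\Omega}$ be the bundle of their kernels. Then $\P(\KK)\to\P(R_d)$ is birational.
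\end{proposition}
\begin{proof}
Consider the incidence variety
$$
I=\{([f],[D])\in\P(R_d)\times\P(U)\colon D(f)=0\}
$$
and its projection $\pi\colon I\to\P(R_d)$. The fiber over $[f]$ is the projectivized kernel of a linear map $U\to R_a$. Since $\dim U>h_a$, it is a nonempty projective space.

By Lemma \ref{surjective}, $\Omega$ contains $\P(W_0)$ and in particular is not empty. The part of $I$ over $\Omega$ is $\P(\KK)$, which is irreducible of dimension
$$
h_a+(h_d-h_a-1)=h_d-1=\dim\P(R_d).
$$
The closed set $\Sigma=\P(U)\setminus\Omega$ is disjoint from the linear subspace $\P(W_0)$ of dimension $h_c-1$. Therefore $\dim\Sigma\leq h_a-h_c$. By Lemma \ref{rank}, the fibers of $I$ over $\Sigma$ have dimension at most $h_d-h_{a-J}-1$. So the part $I_{\Sigma}$ of $I$ over $\Sigma$ satisfies
$$
\dim I_{\Sigma}\leq h_d-1+(h_a-h_{a-J}-h_c)<h_d-1 .
$$
A general fiber of $\pi$ is thus contained in $\P(\KK)$. It follows that $\P(\KK)\to\P(R_d)$ is dominant, and hence generically finite. Its general fiber is a projective space, so it is a single point.
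\end{proof}

\begin{example}
For $n=3$, $c=3$ and $d=54$, the module $W_0\oplus W_2\oplus W_3\oplus W_8$ has dimension $10+81+154+1134=h_{51}+1$. It is the one used in \cite[Section 4]{BBK}, where the ranks are verified by computer. Inequality \eqref{key} is far from true here, since $h_c=10$. To use Proposition \ref{doublebundle} we have to let $c$ grow with $d$.
\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Submodules of Prescribed Dimension}\label{sums}

We now choose the parameters. The two constants
$$
g=2^{\binom{2m-1}{2}}\binom{2m}{m},\qquad L=n!\,(m-1)!\,g
$$
depend only on $n$. Given $d$, put
\begin{equation}\label{parameters}
t=\lfloor d^{1/n}\rfloor,\qquad J=3t,\qquad c=Lt^m,\qquad a=d-c .
\end{equation}
Note that $n$ divides $c$. Since $a=(1+o(1))\,t^{m+1}$, we have $J\leq a$ for large $d$. Let $P$ be the polynomial \eqref{P} for this value of $c$. It is positive and increasing for $x\geq 0$.

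\begin{lemma}\label{estimates}
For large $d$, inequality \eqref{key} holds and $P(0)+P(1)+\cdots+P(t)>h_a+1$. Moreover $P(J)=O(h_a/t)$.
\end{lemma}
\begin{proof}
We have
$$
h_c=(1+o(1))\frac{L^m}{m!}\,t^{m^2},\qquad
h_a-h_{a-J}\leq J\binom{a+m-1}{m-1}=(1+o(1))\frac{3m}{m!}\,t^{m^2},
$$
and $L^m>3m$. Similarly,
$$
\sum_{j=0}^tP(j)=h_th_{c+t}=(1+o(1))\frac{L^m}{(m!)^2}\,t^{m^2+m},\qquad
h_a=(1+o(1))\frac{1}{m!}\,t^{m^2+m},
$$
and $L^m>m!$. Finally, \eqref{P} gives $P(J)\asymp t^{m^2+m-1}$.
\end{proof}

\begin{lemma}\label{congruences}
Let $j,j'\geq 0$ be integers. If $j\equiv j'\pmod L$, then $P(j)\equiv P(j')\pmod g$. If $L$ divides $j$, then $P(j)\equiv 1\pmod g$.
\end{lemma}
\begin{proof}
The expression $m!\,(m-1)!\,P(x)$ is a polynomial in $x$ and $c$ with integer coefficients, whose value at $x=c=0$ is $m!\,(m-1)!$. Both claims follow, because $L$ divides $c$ and $m!\,(m-1)!\,g$ divides $L$.
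\end{proof}

Sums of consecutive values of $P$ come within $P(J)$ of the number $h_a+1$. To correct the error we will exchange some summands for others of nearly the same total dimension.

\subsection{Switches}
Write $\Delta_k\phi(x)=\phi(x+k)-\phi(x)$. The subset sums of $k,2k,\dots,2^{i-1}k$ are all distinct, so
\begin{equation}\label{difference}
\Delta_k\Delta_{2k}\cdots\Delta_{2^{i-1}k}\,\phi(x)=\sum_{j\in X^+}\phi(j)-\sum_{j\in X^-}\phi(j)
\end{equation}
for a partition $X^+\sqcup X^-$ of the progression $\{x+lk\colon 0\leq l<2^i\}$ that does not depend on $\phi$.

\begin{definition}
A type is a pair $(i,k)$ which is either $(2m-1,1)$, or satisfies
$$
1\leq i\leq 2m-1,\qquad k\in\{L,2L,4L,8L,\dots\},\qquad 2^ik\leq t/2 .
$$
A switch of type $(i,k)$ is the pair $(X^+,X^-)$ in \eqref{difference} for an integer $x$ with $2t<x\leq 5t/2$. Its support is $X^+\cup X^-$, and its value is the integer \eqref{difference} for $\phi=P$.
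\end{definition}

There are $O(\log t)$ types. For large $d$, every support is contained in $(2t,3t]$.

\begin{lemma}\label{scales}
Put $Y=2^{2m}g\,P(J)$. There is a constant $C$, depending only on $n$, such that the following hold for large $d$.
\begin{enumerate}[(a)]
\item The value of every switch is a positive multiple of $g$, and is at most $Y$.
\item For every real $y\in[g,Y]$ there is a type all of whose switches have values in $[y/C,\,y]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Writing each difference as an integral, we see that a switch of type $(i,k)$ has value
\begin{equation}\label{meanvalue}
2^{\binom i2}\,k^i\,P^{(i)}(\xi)\qquad\text{for some }\xi\in[2t,3t].
\end{equation}
The polynomial $P$ has degree $2m-1$ and positive coefficients, so this number is positive. The leading coefficient of $P$ is $2/(m!\,(m-1)!)$, so $P^{(2m-1)}=\binom{2m}{m}$. Hence every switch of type $(2m-1,1)$ has value exactly $g$. For the other types $L$ divides $k$, and the value is a multiple of $g$ by Lemma \ref{congruences}. The upper bound in (a) is clear from \eqref{difference}.

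Up to a constant depending only on $n$, the polynomial $P$ is a product of $2m-1$ monic linear factors. On $[2t,3t]$, there are $m-1$ factors of size $\asymp t$ and $m$ factors of size $\asymp t^m$. The derivative $P^{(i)}$ is a constant times the elementary symmetric function of degree $2m-1-i$ in these factors, so it is comparable to the product of the $2m-1-i$ largest ones. Thus $P^{(i)}(\xi)\asymp t^{\nu_i}$, where
$$
\nu_i=\begin{cases} m^2+m-1-i & \text{if } 0\leq i\leq m-1,\\ m(2m-1-i) & \text{if } m-1\leq i\leq 2m-1.\end{cases}
$$
The difference $\nu_{i-1}-\nu_i$ equals $1$ for $i\leq m-1$ and equals $m$ for $i\geq m$. In both cases
\begin{equation}\label{overlap}
\nu_{i-1}\leq\nu_i+i .
\end{equation}

By \eqref{meanvalue}, a switch of type $(i,k)$ has value $\asymp k^it^{\nu_i}$. Fix $i$, and let $k$ run through its allowed values $L,2L,4L,\dots$. The numbers $k^it^{\nu_i}$ form a geometric progression of ratio $2^i$, with first term $\asymp t^{\nu_i}$ and last term $\asymp t^{\nu_i+i}$. By \eqref{overlap}, every number in $[t^{\nu_i},t^{\nu_{i-1}}]$ is within a bounded factor of one of them. These intervals cover $[1,t^{\nu_0}]$, and $Y\asymp t^{\nu_0}$.

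So there is a constant $C_0\geq 1$ such that, for each $y'\in[1,Y]$, all switches of some type have values in $[y'/C_0,\,C_0y']$. Now (b) holds with $C=C_0^2$. If $y\geq C_0$, take $y'=y/C_0$. If $g\leq y<C_0$, take the type $(2m-1,1)$.
\end{proof}

\begin{lemma}\label{reserve}
For large $d$ there is a family of $O(\log t)$ switches with pairwise disjoint supports such that every multiple of $g$ in $[0,Y]$ is the sum of the values of a subfamily.
\end{lemma}
\begin{proof}
Choose $\lceil 2C\rceil$ switches of each type, one at a time. At each step $O(\log t)$ integers are already occupied, and each of them rules out at most $2^{2m-1}$ starting points $x$. There are $\lfloor t/2\rfloor$ starting points, so the supports can be kept disjoint.

Let $\sigma_1\leq\sigma_2\leq\cdots\leq\sigma_N$ be the values of these switches. We claim that
\begin{equation}\label{complete}
\sigma_l\leq g+\sigma_1+\cdots+\sigma_{l-1}\qquad\text{for all } l.
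\end{equation}
This is clear if $\sigma_l=g$. Otherwise $\sigma_l/2\in[g,Y]$, and Lemma \ref{scales}(b) provides at least $2C$ members of the family with values in $[\sigma_l/(2C),\,\sigma_l/2]$. They precede $\sigma_l$ in the list, and their sum is at least $\sigma_l$.

All the $\sigma_l$ are multiples of $g$. By \eqref{complete} and induction on $l$, the subset sums of $\sigma_1,\dots,\sigma_l$ are exactly the multiples of $g$ between $0$ and $\sigma_1+\cdots+\sigma_l$. Finally, Lemma \ref{scales}(b) with $y=Y$ shows that $\sigma_1+\cdots+\sigma_N\geq Y$.
\end{proof}

\subsection{The choice of summands}

\begin{proposition}\label{subsetsum}
For large $d$ there is a set $S\subset\{0,1,\dots,J\}$ with $0\in S$ and
$$
\sum_{j\in S}P(j)=h_a+1 .
$$
\end{proposition}
\begin{proof}
Take the switches of Lemma \ref{reserve}, and let $S_0\subset(2t,3t]$ be the union of their parts $X^-$. For $0\leq l\leq t$ put
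$$
r_l=h_a+1-\sum_{j\in S_0}P(j)-\sum_{j=0}^{l}P(j).
$$
The set $S_0$ has $O(\log t)$ elements, and $P(J)=O(h_a/t)$. Hence $r_0\geq gP(J)$ for large $d$. On the other hand $r_t<0$ by Lemma \ref{estimates}, and consecutive terms of the sequence differ by at most $P(J)$. So there is an $l$ with
$$
gP(J)\leq r_l<(g+1)P(J).
$$

Let $\rho\in\{0,\dots,g-1\}$ be the residue of $r_l$ modulo $g$. For large $d$ we can choose a set $S_1$ of $\rho$ multiples of $L$ in $(t,2t]$. By Lemma \ref{congruences}, the number
$$
r=r_l-\sum_{j\in S_1}P(j)
$$
is a multiple of $g$, and it lies in $[0,Y]$. Thus $r$ is the sum of the values of some of our switches. For each of these, replace $X^-$ by $X^+$ in $S_0$. The resulting set $S_0'\subset(2t,3t]$ satisfies $\sum_{j\in S_0'}P(j)=\sum_{j\in S_0}P(j)+r$. We can take
$$
S=\{0,\dots,l\}\sqcup S_1\sqcup S_0'. \qedhere
$$
\end{proof}

\begin{theorem}\label{unique}
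Fix $n\geq 3$. For every large $d$ there are a positive multiple $c$ of $n$ and an $SL_n$-submodule $U\subset \Hom(R_d,R_{d-c})$, containing the operators of order $c$ with constant coefficients, with the following property. Let $\Omega\subset\P(U)$ be the open set of surjective operators and $\KK$ the bundle of their kernels. Then the natural map $\P(\KK)\to\P(R_d)$ is birational. Moreover, $c$ and $\rk\KK$ tend to infinity with $d$.
\end{theorem}
\begin{proof}
Use the parameters \eqref{parameters}, and put $U=\bigoplus_{j\in S}W_j$ with $S$ as in Proposition \ref{subsetsum}. Then $W_0\subset U$ and $\dim U=h_a+1$. Inequality \eqref{key} holds by Lemma \ref{estimates}, so Proposition \ref{doublebundle} applies. Finally $\rk\KK=h_d-h_a\geq c$, and $c=Lt^m$ tends to infinity.
\end{proof}

\begin{remark}
The two halves of the proof pull in opposite directions. For $\mathcal{D}$ to have dimension comparable to $h_a$ we need $cJ\asymp d$. Inequality \eqref{key} then asks for $c$ to be at least a constant times $J^m$, while the overlap \eqref{overlap} at $i=m$ asks for $c=O(J^m)$. This explains the exponents in \eqref{parameters}.
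\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The Quotient: Moduli of Hypersurfaces}\label{moduli}

The birational map of Theorem \ref{unique} is $G$-equivariant, so $\HH_{d,n}\sim\P(\KK)/G$. Unless $n$ divides $d$, the bundle $\KK$ is not a $G$-vector bundle and Lemma \ref{noname} does not apply to it. We get around this by splitting off a small module of the same weight.

\begin{proposition}\label{periodic}
Let $b$ be the integer with $4\leq b<n+4$ and $b\equiv d\pmod n$. For large $d$,
$$
\HH_{d,n}\sim\HH_{b,n}\times\P^{\,h_d-h_b}.
$$
\end{proposition}
\begin{proof}
Let $c$, $U$, $\Omega$ and $\KK$ be as in Theorem \ref{unique}. We may assume that $c\geq 4$ and $\rk\KK>h_b$. Since $n$ divides $c$, the module $U$ has weight $0$. It has $R_c^{\vee}$ as a direct summand, so there is a dominant equivariant map $\P(U)\dashrightarrow\P(R_c^{\vee})$. Therefore $G$ acts generically freely on $\Omega$.

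The bundles $\KK$ and $\mathcal{E}=R_b\otimes\mathcal{O}_{\Omega}$ have the same weight modulo $n$. Hence $\mathcal{H}om(\mathcal{E},\KK)$ and $\mathcal{H}om(\KK,\mathcal{E})$ are $G$-vector bundles. By Lemma \ref{noname}, both have invariant frames after $\Omega$ is replaced by a dense invariant open subset. Every element of a fiber then extends to an invariant section. In this way we obtain equivariant maps
$$
\iota\colon\mathcal{E}\to\KK,\qquad \varphi\colon\KK\to\mathcal{E}
$$
such that $\varphi\circ\iota$ is the identity at one chosen point. Shrink $\Omega$ to the invariant open set where $\varphi\circ\iota$ is invertible. Then $\KK\cong\mathcal{E}\oplus\KK'$ equivariantly, with $\KK'=\ker\varphi$.

The open set $\P(\KK)\setminus\P(\KK')$ is the total space of the vector bundle $\mathcal{H}om(\mathcal{O}_{\P(R_b)}(-1),\KK')$ over $\Omega\times\P(R_b)$. This bundle has weight $0$ and rank $h_d-h_a-h_b$. By Lemma \ref{noname},
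$$
\HH_{d,n}\sim\P(\KK)/G\sim\big(\P(U)\times\P(R_b)\big)/G\times\P^{\,h_d-h_a-h_b}.
$$
The action on $\P(R_b)$ is generically free, and $U$ is a $G$-module of dimension $h_a+1$. A last application of Lemma \ref{noname} gives $(\P(U)\times\P(R_b))/G\sim\HH_{b,n}\times\P^{\,h_a}$.
\end{proof}

Our main result now follows from the description of the stable types in Section \ref{prelim}.

\begin{theorem}\label{main}
For every $n\geq 3$ there is an integer $d_0(n)$ with the following property. Let $d\geq d_0(n)$ and $e=\gcd(d,n)$. Then $\C(\HH_{d,n})$ is isomorphic to a purely transcendental extension of $Z_{n,e}$, and $\HH_{d,n}$ is rational if and only if it is stably rational. It is rational provided that, for each prime $p$ dividing $e$, the largest power of $p$ dividing $n$ is at most $7$.
\end{theorem}
\begin{proof}
For each $b$ with $4\leq b<n+4$, Lemma \ref{stabletype} gives $\C(\HH_{b,n})\approx Z_{n,\gcd(b,n)}$. There are finitely many such $b$. So there is an integer $N_0$ such that, for all of them and all $N\geq N_0$:
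\begin{itemize}
\item the field $\C(\HH_{b,n}\times\P^N)$ is isomorphic to a purely transcendental extension of $Z_{n,\gcd(b,n)}$;
\item if $\HH_{b,n}$ is stably rational, then $\HH_{b,n}\times\P^N$ is rational.
\end{itemize}
Choose $d_0(n)$ so that, for $d\geq d_0(n)$, Proposition \ref{periodic} holds and $h_d-h_{n+3}\geq N_0$. Since $b\equiv d\pmod n$ implies $\gcd(b,n)=e$, the first two assertions follow. The third is then a consequence of Proposition \ref{stablyrational}.
\end{proof}

\begin{corollary}\label{cor420}
If $n\geq 3$ divides $420$, then $\HH_{d,n}$ is rational for all sufficiently large $d$. In particular this holds for hypersurfaces in $\P^3$, $\P^4$, $\P^5$ and $\P^6$.
\end{corollary}
\begin{proof}
Every prime power dividing $420=4\cdot 3\cdot 5\cdot 7$ is at most $7$.
\end{proof}

\begin{remark}
We do not prove rationality for all $n$. By Theorem \ref{main}, $\HH_{d,n}$ is rational for all large multiples $d$ of $n$ if and only if $K_n$ is stably rational. Extending Corollary \ref{cor420} to another value of $n$ would therefore prove the stable rationality of the invariants of $n\times n$ matrices. Also, we have made no attempt to optimize $d_0(n)$. The constants of Section \ref{sums} are very large, and the argument gives no information in small degree.
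\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
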